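\documentclass[10pt]{article}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Convergence and phase structure of two-dimensional\\ $P(\Phi)$ Quantum Field Theory}
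\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $P(\Phi)_2$ measures on spheres and on tori of growing size converge, without passing to a subsequence, to a common limit. For a general polynomial this holds for all but countably many external fields, and the limit satisfies all Osterwalder-Schrader axioms, including clustering. For quartic polynomials convergence holds for all parameters, including the critical point and the coexistence line. At zero field the limit is then the even mixture of at most two pure phases. The phase transition is sharp and has no latent heat. The main new tool is a random walk inequality that is uniform in the lattice spacing.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the infinite volume limit of the Euclidean $P(\Phi)_2$ model at arbitrary coupling. Duch, Dybalski and Jahandideh~\cite{DDJ} showed that the measures of this model on spheres of growing radius have accumulation points, each of which satisfies the Osterwalder-Schrader axioms~\cite{OS} except possibly clustering. They left open whether the limit exists and whether it clusters. We settle both questions for every polynomial at generic external field. For the quartic model we prove convergence for every value of the parameters and decompose the limit into pure phases. The hard case is that of zero field at or below the critical temperature, where one has to exclude additional phases without the help of a small parameter.

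Let $n\geq4$ be even, $\lambda>0$, and
\[
P(\tau)=\tau^n/n+a_{n-1}\tau^{n-1}+\ldots+a_1\tau,\qquad h:=-\lambda a_1 .
\]
We call $h$ the external field. For $R\in\bN_+$ let $\Sigma_R$ be either the round sphere of radius $R$ or the flat torus $(\bR/2R\bZ)^2$, with area measure $\rho_R$ and Laplacian $\Delta_R$. Let $\nu_R$ be the centered Gaussian measure with covariance $(1-\Delta_R)^{-1}$ and set
\[
\mu_R(\rd\phi):=\frac1{Z_R}\exp\Big(-\lambda\int_{\Sigma_R}\wick{P(\phi)}\,\rd\rho_R\Big)\nu_R(\rd\phi),
\qquad p_R:=\frac{\log Z_R}{\rho_R(\Sigma_R)},
\]
where the Wick ordering refers to $\nu_R$. We regard $\mu_R$ as a measure on $\mathscr S'(\bR^2)$ by pulling the field back along $\jmath_R:\bR^2\to\Sigma_R$. This map is the stereographic parametrization used in~\cite{DDJ} for the sphere, and the quotient map for the torus.

A probability measure $\mu$ on $\mathscr S'(\bR^2)$ is called \emph{admissible} if it is Euclidean invariant, reflection positive, and satisfies $\int\exp(\phi(f)^n)\,\mu(\rd\phi)\leq2$ for all $f$ in some centered ball of a Schwartz semi-norm. It is called a \emph{pure phase} if it is also mixing, that is, $\mu(F\,\tau_xF')\to\mu(F)\mu(F')$ as $|x|\to\infty$ for all $F,F'\in L_2(\mu)$, where $\tau_x$ is the translation by $x$. A pure phase satisfies all Osterwalder-Schrader axioms. By~\cite[Theorem~1.1 and Sec.~6]{DDJ}, the sequence $(\mu_R)$ on spheres is tight and its accumulation points are admissible. Our results are the following.

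\begin{thm}\label{thm:general}
For every $P$ and $\lambda$ the pressure $p:=\lim_{R\to\infty}p_R$ exists, is convex in $h$, and is the same for spheres and tori. Suppose that $p$ is differentiable in $h$ at the given parameters, which excludes at most countably many $h$ when the other parameters are fixed. Then the whole sequence $(\mu_R)$ converges weakly. The limit $\mu_h$ is the same for spheres and tori and is a pure phase.
\end{thm}

For $n=4$ a constant shift of the field removes the cubic term, by the Cameron-Martin formula. So we may assume that
\begin{equation}\label{eq:quartic}
\tfrac12\tau^2+\lambda P(\tau)=\tfrac\lambda4\tau^4+\tfrac a2\tau^2-h\tau,\qquad a,h\in\bR.
\end{equation}
Let $\chi_R:=\partial_h^2p_R$ be the susceptibility and $a_c:=\inf\{a\,|\,\sup_R\chi_R(a,0)<\infty\}$.

\begin{thm}\label{thm:quartic}
Let $n=4$. For all $\lambda>0$ and $a,h\in\bR$ the whole sequence $(\mu_R)$ converges weakly, and the limit is the same for spheres and tori. Moreover:
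\begin{enumerate}
\item[(A)] If $h\neq0$, the limit is a pure phase.
\item[(B)] If $h=0$, the limit equals $\frac12(\mu^++\mu^-)$, where $\mu^\pm=\lim_{h\to0^\pm}\mu_h$ are pure phases in which the field has mean $\pm m_*(a)$, $m_*(a)\geq0$. The limit is itself a pure phase if and only if $m_*(a)=0$.
\item[(C)] The critical value $a_c$ is the same for spheres and tori. We have $m_*(a)=0$ for $a>a_c$, and $m_*(a)^2\geq\frac2{9\lambda}(a_c-a)$ for $a<a_c$.
\item[(D)] The pressure is differentiable in $a$, and $\partial_ap$ is continuous in $(a,h)\in\bR^2$.
\end{enumerate}
\end{thm}

\begin{rem}
Thus the quartic theory has a unique vacuum if $h\neq0$ or $a>a_c$, exactly two vacua if $h=0$ and $a<a_c$, and at most two at the critical point. The value $a_c$ is finite by~(C) and~\cite{GJS75}. The limit of the periodic measures is invariant under all rotations at every coupling, although no torus has this symmetry.
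\end{rem}

\begin{rem}
We do not decide whether $m_*(a_c)=0$. Continuity of the magnetization in two dimensions is posed as an open problem in~\cite{GPPS} already for the lattice model. We also do not classify all solutions of the DLR equations, and for $n\geq6$ we do not prove convergence at the exceptional values of $h$.
\end{rem}

\begin{proof}[Proof of Theorems~\ref{thm:general} and~\ref{thm:quartic}]
The pressure is constructed in Sec.~\ref{sec:thermo}, and the rest of Theorem~\ref{thm:general} is proved in Sec.~\ref{sec:unique}. Part~(A) of Theorem~\ref{thm:quartic} follows from Theorem~\ref{thm:general} and Lemma~\ref{lem:bounds}. Part~(D) is Proposition~\ref{prop:latent}. Convergence at $h=0$ and Part~(B) are Proposition~\ref{prop:zero}. Part~(C) is Proposition~\ref{prop:sharp}.
\end{proof}

The classical theory is presented in~\cite{GJ,Simon}. Expansions control the model at weak coupling~\cite{GJS74} and deep in the two-phase region~\cite{GJS76}. For even polynomials with a linear term, monotonicity gives the limit with half-Dirichlet boundary conditions~\cite{GRS75}, and in the quartic case its vacuum is unique when $h\neq0$~\cite{Si75}. Fr\"ohlich and Simon~\cite{FS} constructed pure phases for every $P$ by imposing a large field outside a growing region. Theorem~\ref{thm:general} is a counterpart, for spheres and tori, of their results and of the uniqueness criterion of Lebowitz and Martin-L\"of~\cite{LML}.

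Our main contribution is Theorem~\ref{thm:quartic} at $h=0$ and $a\leq a_c$. The closest continuum result is due to Bauerschmidt, Dagallier and Weber~\cite{BDW}. They proved that the $\Phi^4_2$ dynamics has a unique invariant measure above the critical point defined by the susceptibility on tori. They point out that the existence of two phases everywhere below this point is known on the lattice but not in the continuum. The later works~\cite{DHYZ} and~\cite{J26} concern weakly coupled $\Phi^4_3$ and subsequential limits, respectively.

On a fixed lattice, sharpness is due to Aizenman, Barsky and Fern\'andez~\cite{ABF}. The analog of~(B) is due to Bodineau~\cite{Bod} and Raoufi~\cite{Rao} for the Ising model, and to Gunaratnam, Panagiotis, Panis and Severo~\cite{GPPS} for $\phi^4$. The proofs in~\cite{Rao,GPPS} use ergodicity and percolation arguments at fixed spacing, and give no estimates that survive the continuum limit. We argue differently, using the random walk representation of Symanzik and of Brydges, Fr\"ohlich and Spencer~\cite{BFS}. In a small field the magnetization is a sum over long walks. If halving the field lowered the mean of $\wick{\phi^2}$ appreciably, a typical walk would gain a very large weight, whereas the total weight can at most double. The resulting inequality is related in spirit to the bounds of~\cite{AG,AF}. Its error term is controlled by the K\"all\'en-Lehmann representation, much as in the sliding-scale infrared bound of~\cite{ADC}, and here we need the rotational invariance proved in~\cite{DDJ}. We also use the variational method of~\cite{BG} and the monotonicity of Ursell functions~\cite{CJN}. Part~(C) adapts the arguments of~\cite{ABF,DCT}.

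The paper is organized as follows. Sec.~\ref{sec:lattice} collects correlation inequalities and transfers them to $\Sigma_R$. Secs.~\ref{sec:thermo} and~\ref{sec:unique} treat general polynomials. Sec.~\ref{sec:walk} contains the random walk inequality, which is used in Sec.~\ref{sec:latent} to exclude latent heat. In Sec.~\ref{sec:zero} we identify the limit at zero field, and in Sec.~\ref{sec:sharp} we prove sharpness. Appendix~\ref{sec:app} contains two Gaussian estimates.

\section{Lattice approximation}\label{sec:lattice}

In the coordinates $\jmath_R$ we have $\rho_R=w_R\,\rd x$ and $\Delta_R=w_R^{-1}\Delta$, where $w_R=(1+|x|^2/4R^2)^{-2}$ on the sphere and $w_R=1$ on the torus. The index $R=\infty$ refers to the plane. We write $\phi(f)=\int\phi f\,\rd x$ and $\Lambda_L=[-L,L]^2$. A \emph{cell} is a unit square with corners in $\bZ^2$. Whenever we consider a square, $R$ is taken so large that $\jmath_R$ is injective and $w_R\geq1/2$ on its unit neighborhood. Constants $c,C>0$ do not depend on $R$ and are locally uniform in the coefficients of $P$.

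Let $d_R$ be the distance on $\Sigma_R$. The kernel $\cG_R$ of $(1-\Delta_R)^{-1}$ has the standard properties
\begin{equation}\label{eq:green}
0\leq\cG_R\leq C(1+\log_+d_R^{-1}),\qquad \int\cG_R(x,\cdot)\,\rd\rho_R=1,\qquad
\cG_R\to\cG_\infty\ \text{ in }L_{q,\mathrm{loc}}(\bR^4),\ q<\infty .
\end{equation}
On the sphere $\cG_R$ is the Green function of $w_R-\Delta$, and the convergence follows from $w_R\uparrow1$.

\begin{dfn}
A \emph{ferromagnet} on a finite set is a probability measure with density proportional to $\exp(-\frac12\phi\cdot A\phi-\sum_xU_x(\phi_x))$. Here $A$ is symmetric, $A_{xy}\leq0$ for $x\neq y$, and the $U_x$ are polynomials of degree $n$ with positive leading coefficients. It is \emph{quartic} if $U_x(\tau)=g_x\tau^4/4-b_x\tau$ with $b_x\geq0$. We write $m_x=\av{\phi_x}$, $G_{xy}=\av{\phi_x\phi_y}$ and $G^T_{xy}=G_{xy}-m_xm_y$. Semicolons denote cumulants.
\end{dfn}

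\begin{rem}\label{rem:GS}
A quartic ferromagnet is a limit of ferromagnetic Ising models, in law and with all moments~\cite{SG}. Replace each site $x$ by $N$ spins and set $\phi_x=c_xN^{-3/4}\sum_i\sigma_{x,i}$ with $c_x^{-4}=3g_x$. Two distinct spins at the sites $x,y$ are coupled with strength $1_{x=y}N^{-1}-A_{xy}c_xc_yN^{-3/2}$, and a spin at $x$ feels the field $b_xc_xN^{-3/4}$. Then let $N\to\infty$.
\end{rem}

\begin{lem}\label{lem:ineq}
In every ferromagnet, increasing functions are positively correlated (FKG). In a quartic ferromagnet the following hold.
\begin{enumerate}
\item[(A)] Moments are non-negative, non-decreasing in each $b_x$, and non-increasing in each $A_{xx}$.
\item[(B)] $\av{\phi_x;\phi_y;\phi_z}\leq0$. Hence $t\mapsto m_x(tb)$ is concave on $[0,\infty)$, $\sum_yG^T_{xy}b_y\leq m_x$, and $\av{\phi_x;\phi_y^2}\leq2m_yG^T_{xy}$.
\item[(C)] $\av{\phi_x^2;\phi_y^2}\leq2(G_{xy}^2-m_x^2m_y^2)\leq4G_{xy}G^T_{xy}$.
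\item[(D)] $\av{\phi_x^3\phi_y}-3G_{xx}G_{xy}$ is non-increasing in each $b_z$.
\end{enumerate}
\end{lem}
\begin{proof}
The FKG inequality, the Griffiths inequalities~(A) and the GHS inequality~(B) can be found in~\cite[Ch.~4]{GJ}. Item~(C) is the Lebowitz inequality $\av{s_xs_yt_xt_y}\leq\av{s_xs_y}\av{t_xt_y}$ for the sum $s$ and the difference $t$ of two independent copies, from the same chapter. By~\cite[Theorem~1]{CJN}, the fourth Ursell function of a ferromagnetic Ising model without field is non-increasing in every coupling. A field can be represented by couplings to one additional spin, which does not change even moments. Thus~(D) follows from Remark~\ref{rem:GS}.
\end{proof}

\begin{dfn}
Fix $R$ and $\epsilon=2^{-j}$. On the torus we use the periodic lattice of spacing $\epsilon$. On the sphere we use $\epsilon\bZ^2\cap(-L,L)^2$ with Dirichlet boundary conditions. Let $\cG^\epsilon$ be the Green function of $w_R-\Delta^\epsilon$. The \emph{lattice model} is the Gaussian measure with covariance $\cG^\epsilon$ reweighted by $\exp(-\lambda\epsilon^2\sum_xw_R(x)\wick{P(\phi_x)})$, with Wick ordering relative to $\cG^\epsilon$. The \emph{continuum limit} is the limit $\epsilon\to0$, followed on the sphere by $L\to\infty$.
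\end{dfn}

The lattice model is a ferromagnet. In the case~\eqref{eq:quartic} with $h\geq0$ it is quartic, with
\begin{equation}\label{eq:param}
g_x=\lambda\epsilon^2w_R(x),\qquad b_x=h\epsilon^2w_R(x),\qquad A=\epsilon^2\big(-\Delta^\epsilon+w_R(x)(a-3\lambda\cG^\epsilon_{xx})\big).
\end{equation}
Let $\av{\cdot}_R$ be the expectation in $\mu_R$. By homogeneity the means $m_R=\partial_hp_R$ of $\phi$ and $e_R$ of $\wick{\phi^2}$ do not depend on the point. We denote the two-point function by $G_R$ and put $G_R^T=G_R-m_R^2$, so that $\chi_R=\int G_R^T(x,\cdot)\,\rd\rho_R$.

\begin{lem}\label{lem:cont}
For fixed $R$ the following hold in the continuum limit.
\begin{enumerate}
\item[(A)] Finitely many variables of the form $\epsilon^2\sum_xw_R(x)f_x\wick{\phi_x^k}$, $1\leq k\leq n$, converge jointly in law and with all moments to the variables $\int f\wick{\phi^k}\,\rd\rho_R$ under $\mu_R$, provided the functions $f$ converge in $L_2(\rho_R)$.
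\item[(B)] $m_x$ and $G_{xy}-\cG^\epsilon_{xy}$ converge boundedly and pointwise to $m_R$ and $G_R-\cG_R$. The last function is continuous and equals $e_R$ on the diagonal. Moreover, $G\to G_R$ in $L_q(\rho_R\otimes\rho_R)$ for all $q<\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
The limit $\epsilon\to0$ in~(A) is the lattice approximation theorem for Dirichlet and periodic boundary conditions~\cite{GRS75,GRS76}, \cite[Ch.~VIII]{Simon}. The weight $w_R$ is smooth and positive on $\Lambda_L$, and moving it from the covariance to the interaction only creates lower order terms with bounded convergent coefficients.

It remains to let $L\to\infty$ on the sphere. Let $X$ have law $\nu_R$ and let $X_L$ be its component along $H^1_0(\Lambda_L)$, which is the Dirichlet field. The Wick powers of $X_L$ are the conditional expectations of those of $X$ given $X_L$. A point has zero capacity, so $\bigcup_LH_0^1(\Lambda_L)$ is dense in $H^1(\Sigma_R)$. Hence the Wick powers converge in every $L_q$ by martingale convergence. The Gibbs densities are bounded in every $L_q$ by Jensen's inequality. This proves~(A).

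Let $V^{(j)}(f)$ be the integral of $\lambda\wick{P^{(j)}(\phi)}$ against $f\,\rd\rho_R$. For the relevant covariance $\cG$ put $\cG_x=\cG(x,\cdot)$. Gaussian integration by parts gives, on the lattice and in the continuum,
\begin{equation}\label{eq:ibp}
m_x=-\av{V'(\cG_x)},\qquad G_{xy}-\cG_{xy}=-\av{V''(\cG_x\cG_y)}+\av{V'(\cG_x)V'(\cG_y)} .
\end{equation}
Every $L_q$ norm of $V^{(j)}(f)$ is bounded by a multiple of $\|f\|_{L_2}$. The functions $\cG_x$ are bounded and convergent in every $L_q$, and their limit depends continuously on $x$. So~(B) follows from~(A).
\end{proof}

In particular $\mu_R$ satisfies the FKG inequality, $G_R^T\geq0$, and expectations of increasing functionals are non-decreasing in $h$.

\section{Thermodynamic limit}\label{sec:thermo}

In this section we compare $\mu_R$ with the planar model whose interaction is restricted to a square. The comparison shows that every accumulation point of $(\mu_R)$ is tangent to the pressure.

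\begin{dfn}
Let $\cF$ be the set of functionals $F=\Gamma(\phi(f_1),\ldots,\phi(f_k))$ with $\Gamma\in C^1_b(\bR^k)$ and $f_j\in C_c^\infty(\bR^2)$. We call $F$ \emph{normalized} if $\sum_j\|\partial_j\Gamma\|_\infty|f_j|\leq f_F$ for some convex combination $f_F$ of indicator functions of cells. In this case we set
\[
S_L:=\phi(1_{\Lambda_L}),\qquad F_L:=\sum_{x\in\bZ^2:\ \mathrm{supp}\,\tau_xf_F\subset\Lambda_{L-1}}\tau_xF .
\]
For $R\leq\infty$ let $X$ have law $\nu_R$, and put $Y_A(\phi)=\lambda\int_A\wick{P(\phi)}\,\rd\rho_R$ and $Z_{R,L}[W]=\bE\, e^{-Y_{\Lambda_L}(X)+W(X)}$.
\end{dfn}

Every element of $\cF$ is a multiple of a normalized one. For normalized $F$ the functionals $\phi(f_F)\pm F$ and $S_L\pm F_L$ are increasing.

\begin{prop}\label{prop:thermo}
For spheres and for tori the following hold.
\begin{enumerate}
\item[(A)] $0\leq p_R\leq C$, and $\av{|\phi(f)|^n}_R\leq C\|f\|_{L_2}^n$ for $f$ supported in a cell.
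\item[(B)] The limit $p=\lim_Rp_R$ exists and equals $\lim_L(4L^2)^{-1}\log Z_{\infty,L}[0]$.
\item[(C)] Let $\mu$ be an accumulation point of $(\mu_R)$ and $m(\mu)$ the mean of its field. For normalized $F$ and $t\geq0$,
\[
p+t\,(m(\mu)+\mu(F))\leq\liminf_{L\to\infty}\,(4L^2)^{-1}\log Z_{\infty,L}[t(S_L+F_L)].
\]
\end{enumerate}
\end{prop}

\begin{rem}
On the torus~(A) holds uniformly over all cells. This gives tightness, and the accumulation points are clearly translation invariant. In both geometries~(A) shows that first and second moments converge along convergent subsequences. It also allows us to use compactly supported test functions from $L_2$.
\end{rem}

\begin{proof}
Write $X=B_1$, where $B$ is a Brownian motion with Cameron-Martin space $H^1(\Sigma_R)$. A drift is a progressively measurable $H^1$-valued process $u$ with $\int_0^1\|u_t\|^2_{H^1}\rd t<\infty$ almost surely. Put $I_u=\int_0^1u_t\,\rd t$. If $\bE\Phi(X)^2+\bE e^{-2\Phi(X)}<\infty$, the Bou\'e-Dupuis formula~\cite{BD,Ust} states that
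\begin{equation}\label{eq:BD}
-\log\bE e^{-\Phi(X)}=\inf_u\bE\Big[\Phi(X+I_u)+\tfrac12\int_0^1\|u_t\|_{H^1}^2\rd t\Big].
\end{equation}
Allowing $u$ to depend on independent randomness does not change the infimum. The quantities
\[
J_A(u)=\bE\Big[Y_A(X+I_u)+\tfrac12\int_0^1\|u_t\|^2_{H^1(A)}\rd t\Big],\quad
\cE_A(u)=\bE\Big[\|I_u\|^n_{L_n(A)}+\int_0^1\|u_t\|^2_{H^1(A)}\rd t\Big]
\]
are additive in $A$ and depend only on the restriction of $u$ to $A$. By Lemma~\ref{lem:local}, for every cell $\square$,
\begin{equation}\label{eq:local}
c\,\cE_\square(u)-C\leq J_\square(u)\leq C\,\cE_\square(u)+C .
\end{equation}

\emph{Step 1.} Take a drift that is optimal for $\Phi=Y_{\Sigma_R}$ up to an error $\varepsilon\leq1$. Conjugate it by an independent Haar distributed isometry of $\Sigma_R$ and call the result $u$. Then $u$ is still $\varepsilon$-optimal, and $J_A(u)$ is proportional to $\rho_R(A)$. Therefore
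\begin{equation}\label{eq:hom}
-\rho_R(A)\,p_R\leq J_A(u)\leq-\rho_R(A)\,p_R+\varepsilon .
\end{equation}
Jensen's inequality gives $p_R\geq0$. Hence~\eqref{eq:local} yields $p_R\leq C$ and $\cE_\square(u)\leq C$.

Let $W$ be the sum of a bounded and a linear functional. Applying~\eqref{eq:BD} to $Y_{\Sigma_R}-sW$ gives $s\,\bE W(X+I_u)\leq\log\av{e^{sW}}_R+\varepsilon$ for all real $s$. Consequently
\begin{equation}\label{eq:law}
\lim_{\varepsilon\to0}\bE W(X+I_u)=\av W_R .
\end{equation}
Taking for $W$ truncations of $|\phi(f)|^n$ and using $\cE_\square(u)\leq C$, we obtain~(A).

\emph{Step 2.} Let $\zeta$ be a $1$-Lipschitz cutoff equal to $1$ on $\Lambda_{L-1}$ and to $0$ outside $\Lambda_L$. We insert $\zeta u$ into~\eqref{eq:BD} for $\Phi=Y_{\Lambda_L}-t(S_L+F_L)$. The outer layer consists of $O(L)$ cells, each contributing $O(1)$ by~\eqref{eq:local}. The functional $F_L$ does not depend on the field in this layer. Letting $\varepsilon\to0$ in~\eqref{eq:hom} and~\eqref{eq:law} we get
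\begin{equation}\label{eq:lower}
\log Z_{R,L}[t(S_L+F_L)]\geq\rho_R(\Lambda_L)\,p_R+t\av{S_L+F_L}_R-C(1+t)L .
\end{equation}

\emph{Step 3.} Let $v$ be optimal for $\Phi=Y_{\Lambda_L}$ up to the error $1$. Then $J_{\Lambda_L}(v)\leq1-\log Z_{R,L}[0]\leq1$, so $\cE_{\Lambda_L}(v)\leq CL^2$. Hence there is an integer $j\in[L-\sqrt L,L)$ such that the layer $T=\Lambda_{j+1}\setminus\Lambda_j$ satisfies $\cE_T(v)\leq CL^{3/2}$. Let $\zeta$ now equal $1$ on $\Lambda_j$ and $0$ outside $\Lambda_{j+1}$, and put $u'=\zeta v+(1-\zeta)u$. Then $J_T(u')\leq CL^{3/2}$. The drift $u$ is $\varepsilon$-optimal and agrees with $u'$ outside $\Lambda_{j+1}$, so
\[
-\rho_R(\Lambda_L)\,p_R\leq J_{\Lambda_{j+1}}(u)\leq J_{\Lambda_{j+1}}(u')+\varepsilon\leq J_{\Lambda_j}(v)+CL^{3/2}\leq J_{\Lambda_L}(v)+CL^{3/2}.
\]
In the last step we used $J_\square\geq-C$ on the cells of $\Lambda_L\setminus\Lambda_j$. Thus
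\begin{equation}\label{eq:upper}
\log Z_{R,L}[0]\leq\rho_R(\Lambda_L)\,p_R+CL^{3/2}.
\end{equation}

By Lemma~\ref{lem:flat} we can let $R\to\infty$ in~\eqref{eq:lower} and~\eqref{eq:upper}. With $t=0$ and $L\to\infty$ this gives~(B). Taking $R\to\infty$ in~\eqref{eq:lower} along a subsequence converging to $\mu$, and using the translation invariance of $\mu$, gives~(C).
\end{proof}

\section{Uniqueness and clustering}\label{sec:unique}

Let $\mu$ be translation invariant. For $H\in L_2(\mu)$ denote by $\overline H$ the $L_2$ limit, as $r\to\infty$, of the averages $H^{(r)}$ of $\tau_xH$ over $x\in\bZ^2\cap\Lambda_r$. We put $M:=\overline{\phi(1_\square)}$, so that $\overline{\phi(f_F)}=M$ for every normalized $F$.

For an admissible measure the K\"all\'en-Lehmann representation~\cite[Sec.~6.2]{GJ} says that the covariance of the field off the diagonal is $\gamma(|x-y|)$, where
\begin{equation}\label{eq:KL}
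\gamma(r)=\gamma_\infty+\int_{(0,\infty)}\mathrm K_0(sr)\,\varrho(\rd s).
\end{equation}
Here $\gamma_\infty\geq0$, $\varrho$ is a positive measure and $\mathrm K_0$ is the modified Bessel function. Hence $\gamma$ is continuous and decreases to $\gamma_\infty=\Var(M)$. By the Bessel equation it is a convex function of $\log r$.

\begin{lem}\label{lem:mixing}
An admissible measure that satisfies the FKG inequality and has constant $M$ is a pure phase.
\end{lem}
\begin{proof}
We follow~\cite{Si73}. Let $F,F'$ be normalized. Adding the two inequalities
\[
\Cov\big(\phi(f_F)\pm F,\ \tau_x(\phi(f_{F'})\mp F')\big)\geq0
\]
and then replacing $F$ by $-F$, we find $|\Cov(F,\tau_xF')|\leq\Cov(\phi(f_F),\tau_x\phi(f_{F'}))$. The right side tends to $\gamma_\infty=0$. It remains to note that $\cF$ is dense in $L_2$.
\end{proof}

\begin{lem}\label{lem:dom}
Let $\mu$ be an accumulation point of $(\mu_R)$ at the field $h$. Suppose that at some field $h'>h$ the sequence converges to a pure phase $\mu_{h'}$. Then for every normalized $F$,
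\[
|\overline F-\mu_{h'}(F)|\leq m(\mu_{h'})-M\qquad\mu\text{-almost surely.}
\]
\end{lem}
\begin{proof}
Let $H=\phi(f_F)\pm F$. Choose a bounded, smooth, non-decreasing function $\psi$ that vanishes exactly on $(-\infty,\mu_{h'}(H)]$. By FKG, $\av{\psi(H^{(r)})}_R$ is non-decreasing in the field. Letting $R\to\infty$ and then $r\to\infty$ gives $\mu(\psi(\overline H))\leq\psi(\mu_{h'}(H))=0$. So $M\pm\overline F\leq m(\mu_{h'})\pm\mu_{h'}(F)$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The functions $p_R$ are convex in $h$. Hence so is $p$, and $m(\mu)$ is a subgradient of $p$ for every accumulation point $\mu$. The FKG inequality for the planar model with interaction in $\Lambda_L$~\cite{GRS75} gives
\[
Z_{\infty,L}[t(S_L+F_L)]\;Z_{\infty,L}[t(S_L-F_L)]\leq Z_{\infty,L}[0]\;Z_{\infty,L}[2tS_L].
\]
The last factor is the partition function at the field $h+2t$. Let $\mu,\mu'$ be accumulation points, each coming from either geometry. We apply Proposition~\ref{prop:thermo}~(C) to $(\mu,F)$ and to $(\mu',-F)$ and obtain
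\[
\mu(F)-\mu'(F)\leq\frac{p(h+2t)-p(h)}t-m(\mu)-m(\mu').
\]
If $p$ is differentiable at $h$, the right side vanishes as $t\downarrow0$. Replacing $F$ by $-F$ shows that $\mu=\mu'$. By tightness the sequence converges. Its limit $\mu_h$ satisfies FKG, and it is admissible by~\cite{DDJ}.

It remains to show that $M$ is constant. By convexity and Proposition~\ref{prop:thermo}~(A), $m_R$ is locally bounded in $h$, uniformly in $R$. Since $\chi_R=\partial_hm_R$, Fatou's lemma shows that $\liminf_R\chi_R(h')<\infty$ for almost every $h'$. Take such an $h'$ at which $p$ is differentiable. As $G_R^T\geq0$, the variance of $S_L$ under $\mu_R$ is at most $C\chi_RL^2$. So $M$ is constant under $\mu_{h'}$, and $\mu_{h'}$ is a pure phase by Lemma~\ref{lem:mixing}.

Now let $h$ be any point of differentiability, and let $h'\downarrow h$ through the values just described. Lemma~\ref{lem:dom} with $F=0$ gives $M\leq\partial_hp(h)$ almost surely under $\mu_h$. The mean of $M$ equals $\partial_hp(h)$, so $M$ is constant and Lemma~\ref{lem:mixing} applies.
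\end{proof}

\section{Random walk bound}\label{sec:walk}

The next proposition bounds the change of $\av{\phi_x^2}$ when the field is halved. Its constants do not depend on the matrix $A$, which is why it survives the continuum limit.

\begin{prop}\label{prop:walk}
Consider a quartic ferromagnet with field $b>0$. Let $\delta_x:=G_{xx}(b)-G_{xx}(b/2)$ and $\beta:=b\cdot m$. There is a symmetric matrix $K$ with $0\leq K_{xy}\leq G_{xy}$ and $Kb=m$ such that for all $\kappa>0$
\begin{equation}\label{eq:key}
\sum_xg_x\delta_x^2\leq\beta+\frac2\kappa\big(\beta\,\cK[G]\big)^{1/2}+3e^{2\kappa^2}\big(\beta\,\cK[G^T]\big)^{1/2},
\end{equation}
where $\cK[H]:=\sum_{x,y}g_xg_ym_xm_yK_{xy}G_{xy}H_{xy}$.
\end{prop}

We first recall the representation of~\cite{BFS} in the form we need. A path $\omega:x\to y$ consists of sites $x=x_0,\ldots,x_k=y$, $k\geq0$, with $x_{i-1}\neq x_i$, and of holding times $s_0,\ldots,s_k>0$. Its local time is $\ell_z=\sum_is_i1_{x_i=z}$. The integral $\int\rd\omega$ sums over the sequences of sites with weight $\prod_i|A_{x_{i-1}x_i}|$ and integrates over the holding times. For $V\geq0$ let $\av\cdot_{b,V}$ be the ferromagnet reweighted by $e^{-V\cdot\phi^2}$. We write $g\ell=(g_x\ell_x)_x$ and put
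\[
z_{b,V}(\omega):=\exp\Big(-\sum_x\big((A_{xx}+2V_x)\ell_x+g_x\ell_x^2\big)\Big)\av{e^{-g\ell\cdot\phi^2}}_{b,V}.
\]
The index $V$ is omitted when $V=0$. The weight depends on $\omega$ only through $\ell$. For a concatenation of paths,
\begin{equation}\label{eq:cocycle}
z_{b,V}(\omega\circ\omega')=z_{b,V}(\omega)\,z_{b,V+g\ell(\omega)}(\omega').
\end{equation}

\begin{lem}\label{lem:BFS}
For every polynomial $F$ and $b\geq0$,
\[
\av{\phi_xF}_{b,V}=\sum_y\int_{x\to y}z_{b,V}(\omega)\,\av{b_yF+\partial_yF}_{b,V+g\ell}\,\rd\omega .
\]
\end{lem}
\begin{proof}
Let $[\,\cdot\,]_V$ be the unnormalized expectation. Integration by parts in $\phi_x$ and the identity $[\phi_x^3F]_V=-\partial_{V_x}[\phi_xF]_V$ give
\[
(A_{xx}+2V_x-g_x\partial_{V_x})[\phi_xF]_V=\sum_{y\neq x}|A_{xy}|\,[\phi_yF]_V+[b_xF+\partial_xF]_V=:\Xi(V).
\]
Integrating along the direction $V_x$ we get
\[
[\phi_xF]_V=\int_0^\infty e^{-(A_{xx}+2V_x)s-g_xs^2}\,\Xi(V+g_xs1_x)\,\rd s .
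\]
We iterate this identity. The quantities $[\phi_yF]_V$ are bounded uniformly in $V\geq0$. So the remainder after $k$ steps is bounded by $C\int_0^\infty e^{CT-cT^2}(CT)^{k-1}\rd T/(k-1)!$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:walk}]
Put $K_{xy}(b)=\int_{x\to y}z_b(\omega)\,\rd\omega$ and $K=K(b)$. Lemma~\ref{lem:BFS} with $F=1$ and $F=\phi_y$ gives
\begin{equation}\label{eq:mG}
m=Kb,\qquad G_{xy}=K_{xy}+\sum_{y'}b_{y'}\int_{x\to y'}z_b(\omega)\av{\phi_y}_{b,g\ell}\,\rd\omega .
\end{equation}
In particular $0\leq K\leq G$ and $K(0)=G(0)$. Define a measure on paths by $\Pi(\rd\omega)=b_{x_0}b_{x_k}z_b(\omega)\,\rd\omega$. Its total mass is $\beta$.

\emph{Step 1: the gain from halving the field is bounded.} For $b'=tb$ with $t\in[0,1]$, the function
\[
V\mapsto\log\av{e^{-V\cdot\phi^2}}_{b'}-\log\av{e^{-V\cdot\phi^2}}_b
\]
vanishes at $V=0$. Its partial derivatives $\av{\phi_x^2}_{b,V}-\av{\phi_x^2}_{b',V}$ are non-negative by Lemma~\ref{lem:ineq}~(A). With $b'=0$ this shows $K\leq K(0)=G(0)$. For $b'=b/2$ we call the function $\Phi(V)$ and abbreviate $\Phi=\Phi(g\ell)\geq0$. Since $z_{b/2}=e^\Phi z_b$,
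\[
\Pi(e^\Phi)=b\cdot K(b/2)\,b=2\,b\cdot m(b/2)\leq2\beta .
\]
It follows that
\begin{equation}\label{eq:Phi}
\Pi(\Phi)\leq\beta,\qquad\Pi(\Phi^2)\leq2\beta .
\end{equation}

\emph{Step 2: moments of the local time.} Cut the path at a time when it visits $x$. By~\eqref{eq:cocycle}, \eqref{eq:mG} and invariance under reversal,
\begin{equation}\label{eq:first}
\Pi(\ell_x)=G_{xx}-K_{xx}\geq G_{xx}(b)-G_{xx}(0)\geq\delta_x\geq0 .
\end{equation}
To estimate $\Pi(\ell_x\ell_y)$, cut the path at two times, which can be ordered in two ways. Fix the middle piece, which joins $x$ to $y$, and sum over the two outer pieces one after the other. By~\eqref{eq:cocycle} each sum gives a mean $\av{\phi_x}_{b,V}$ or $\av{\phi_y}_{b,V}$ with some $V\geq0$. These are at most $m_x$ and $m_y$. Hence
\begin{equation}\label{eq:second}
\Pi(\ell_x\ell_y)\leq2m_xm_yK_{xy}.
\end{equation}

\emph{Step 3: a lower bound on the gain.} Fix a path and put
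\[
Y=g\ell\cdot\phi^2,\qquad D=\sum_xg_x\ell_x\delta_x,\qquad
Q=\sum_{x,y}g_xg_y\ell_x\ell_yG_{xy}^2,\qquad Q^T=\sum_{x,y}g_xg_y\ell_x\ell_yG_{xy}G_{xy}^T.
\]
Let $\tilde Y=Y-\av Y_b$ and $\psi(\theta)=\log\av{e^{-\theta\tilde Y}}_b$. For $\theta\in(0,1]$, monotonicity of $\Phi(V)$ and Jensen's inequality at the field $b/2$ give
\[
\Phi\geq\Phi(\theta g\ell)\geq\theta D-\psi(\theta).
\]
For $s\geq0$ the number $\psi''(s)$ is the variance of $Y$ in $\av\cdot_{b,sg\ell}$. By Lemma~\ref{lem:ineq}~(C) and~(A) it is at most $2Q$, so $\psi(s)\leq s^2Q$. Lemma~\ref{lem:ineq}~(C) also gives $\av{\tilde Y^2}_b\leq4Q^T$. From $e^t-1\leq te^t$ and the Cauchy-Schwarz inequality,
\[
\psi(\theta)\leq\av{e^{-\theta\tilde Y}-1}_b\leq\theta\,\av{\tilde Y^2}_b^{1/2}\,e^{\psi(2\theta)/2}\leq2\theta\sqrt{Q^T}\,e^{2\theta^2Q}.
\]
Choosing $\theta=\min(1,\kappa/\sqrt Q)$ we conclude that
\[
D\leq\Phi+\kappa^{-1}\Phi\sqrt Q+2e^{2\kappa^2}\sqrt{Q^T}.
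\]

We integrate this with respect to $\Pi$. By~\eqref{eq:first}, $\Pi(D)\geq\sum_xg_x\delta_x^2$. By~\eqref{eq:second}, $\Pi(Q)\leq2\cK[G]$ and $\Pi(Q^T)\leq2\cK[G^T]$. Now~\eqref{eq:key} follows from~\eqref{eq:Phi} and the Cauchy-Schwarz inequality.
\end{proof}

\section{Absence of latent heat}\label{sec:latent}

From now on $P$ is given by~\eqref{eq:quartic}, so that $e_R=-2\partial_ap_R$. The pressure is even in $h$. We take $h\geq0$ and let $(a,h)$ vary in a compact set. By Lemmas~\ref{lem:ineq} and~\ref{lem:cont}, $m_R$ and $e_R$ are non-decreasing in $h$ and non-increasing in $a$.

\begin{prop}\label{prop:latent}
The pressure is differentiable in $a$ at every point. The function $e:=-2\partial_ap$ is jointly continuous, and $e_R\to e$ for spheres and for tori.
\end{prop}

The proof relies on two lemmas.

\begin{lem}\label{lem:bounds}
In both geometries $m_R+|e_R|\leq C$ and $|G_R-\cG_R|\leq C$. For $h>0$ we have $\chi_R\leq C/h$ and $|\partial_ae_R|\leq C/h$. In particular, $p$ is differentiable in $h$ and in $a$ whenever $h\neq0$.
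\end{lem}
\begin{proof}
The first bound holds because $p_R$ is convex and locally bounded, uniformly in $R$. In~\eqref{eq:ibp} the term with $V''$ equals $-(3\lambda e_R+a-1)\int\cG_x\cG_y\,\rd\rho_R$, which is bounded by~\eqref{eq:green}. The last term in~\eqref{eq:ibp} is a positive definite kernel that is constant on the diagonal. Its diagonal value is bounded, since the two terms add up to $e_R$ there. This proves $|G_R-\cG_R|\leq C$.

Lemma~\ref{lem:ineq}~(B) gives $h\chi_R\leq m_R$. Lemma~\ref{lem:ineq}~(C) gives
\[
|\partial_ae_R|\leq2\int(G_RG_R^T)(x,\cdot)\,\rd\rho_R\leq C+C\chi_R .
\]
So $\partial_h^2p_R$ and $\partial_a^2p_R$ are bounded locally uniformly in $h>0$, which implies the last claim.
\end{proof}

\begin{lem}\label{lem:halving}
For spheres, $\displaystyle\lim_{h\downarrow0}\,\sup_a\,\limsup_{R\to\infty}\big(e_R(a,h)-e_R(a,h/2)\big)=0$.
\end{lem}
\begin{proof}
Write $G_R^T(x,y)=\gamma_R(d_R(x,y))$. We first show that $\gamma_R$ is non-increasing. Extend it to $(0,2\pi R)$ symmetrically about $\pi R$. The measure $\mu_R$ is reflection positive with respect to a great circle~\cite[Sec.~8]{DDJ}. Applying this to points on a half great circle perpendicular to it, we see that the kernel $\gamma_R(s+t)$ is positive definite on $(0,\pi R)$. So $\gamma_R$ is midpoint convex. Being continuous and symmetric, it is non-increasing on $(0,\pi R]$.

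We now apply Proposition~\ref{prop:walk} to the lattice model. For $H\in\{G,G^T\}$ put $F_{xy}=m_xm_yG_{xy}H_{xy}$. For any $\eta\geq0$ we have $K_{xy}F_{xy}\leq\eta K_{xy}+G_{xy}(F_{xy}-\eta)_+$. By~\eqref{eq:param}, $Kg=\lambda m/h$. Therefore
\[
\cK[H]\leq\frac{\lambda\eta}h\sum_xg_xm_x+\sum_{x,y}g_xg_yG_{xy}(F_{xy}-\eta)_+ .
\]
The right side converges in the continuum limit by Lemma~\ref{lem:cont}~(B). Given $r\in[1,R]$, let $\eta$ be the supremum of the limit of $F$ over $d_R\geq r$. By Lemma~\ref{lem:bounds} and~\eqref{eq:green}, the limit of the right side, divided by $\rho_R(\Sigma_R)$, is then at most $C(\eta/h+r^2)$. For $H=G$ we take $r=1$, so that $\eta\leq C$. For $H=G^T$ we have $\eta\leq C\gamma_R(r)$. The limit of $\beta/\rho_R(\Sigma_R)$ is $hm_R\leq Ch$. Thus~\eqref{eq:key} gives
\begin{equation}\label{eq:keycont}
\big(e_R(a,h)-e_R(a,h/2)\big)^2\leq C\Big(h+\kappa^{-1}+e^{2\kappa^2}\big(\gamma_R(r)+hr^2\big)^{1/2}\Big).
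\end{equation}

Let $\gamma$ be the function~\eqref{eq:KL} for the limit measure $\mu_h$, which exists by Lemma~\ref{lem:bounds} and Theorem~\ref{thm:general}. Second moments converge and $\gamma_R$ is monotone, so $\gamma_R(r)\to\gamma(r)$ for $r>0$. Lemma~\ref{lem:bounds} gives $\gamma(1)\leq C$ and $\pi s^2\gamma(s)\leq\limsup_R\chi_R\leq C/h$ for all $s>0$. Fix $\alpha\in(0,1)$ and take $r=\alpha h^{-1/2}$ and $s=\alpha^{-1}h^{-1/2}$, with $h$ so small that $r\geq1$. Since $\gamma$ is convex in the logarithm of its argument,
\[
\gamma(r)\leq\gamma(s)+\gamma(1)\,\frac{\log(s/r)}{\log s}\leq C\alpha^2+C\,\frac{\log(1/\alpha)}{\log(1/h)} .
\]
We insert this and $hr^2=\alpha^2$ into~\eqref{eq:keycont}. The claim follows on letting $R\to\infty$, $h\to0$, $\alpha\to0$ and $\kappa\to\infty$, in this order.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:latent}]
It suffices to prove differentiability at $h=0$. The remaining claims then follow because derivatives of convergent convex functions converge at points of differentiability. We work on spheres.

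Fix $k\in\bN_+$. For small $\varepsilon>0$ put $h_1=2^k\varepsilon$ and $h_0=2^{-k}\varepsilon$. By monotonicity and Lemma~\ref{lem:bounds},
\[
e_R(a-\varepsilon,0)\leq e_R(a-\varepsilon,h_1)\leq e_R(a+2\varepsilon,h_1)+C2^{-k}.
\]
Applying Lemma~\ref{lem:halving} $2k$ times gives
\[
\lim_{\varepsilon\to0}\limsup_{R\to\infty}\big(e_R(a+2\varepsilon,h_1)-e_R(a+2\varepsilon,h_0)\big)=0 .
\]
Finally, $e_R=-2\partial_ap_R$ and $|p_R(a',h_0)-p_R(a',0)|\leq Ch_0$ imply
\[
e_R(a+2\varepsilon,h_0)-e_R(a+\varepsilon,0)\leq\frac1\varepsilon\int_{a+\varepsilon}^{a+2\varepsilon}\big(e_R(a',h_0)-e_R(a',0)\big)\rd a'\leq C2^{-k}.
\]
Adding the three estimates we obtain
\[
\limsup_{\varepsilon\to0}\,\limsup_{R\to\infty}\big(e_R(a-\varepsilon,0)-e_R(a+\varepsilon,0)\big)\leq C2^{-k}.
\]
By convexity the left side dominates the jump of $2\partial_ap(\cdot,0)$ at $a$. Since $k$ is arbitrary, there is no jump.
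\end{proof}

\section{Zero external field}\label{sec:zero}

In this section we fix $a$ and put $m_*:=\lim_{h\downarrow0}m(\mu_h)$. The limit exists by monotonicity.

\begin{prop}\label{prop:zero}
There is a pure phase $\mu^+$ with $m(\mu^+)=m_*$ such that $\mu_h(F)\to\mu^+(F)$ as $h\downarrow0$ for all $F\in\cF$. Let $\mu^-$ be its image under $\phi\mapsto-\phi$. At $h=0$ the sequence $(\mu_R)$ converges to $\frac12(\mu^++\mu^-)$, for spheres and for tori. This measure is a pure phase if and only if $m_*=0$.
\end{prop}

\begin{proof}
Let $\mu$ be an accumulation point at $h=0$. It is invariant under $\phi\mapsto-\phi$. Lemma~\ref{lem:dom} with $F=0$ gives $M\leq m_*$, and hence $|M|\leq m_*$ almost surely. By Lemma~\ref{lem:twopoint} below and the continuity of $e$,
\[
\mu(S_L^2)\geq\limsup_{h\downarrow0}\mu_h(S_L^2)\geq(4L^2m_*)^2 .
\]
Letting $L\to\infty$ gives $\mu(M^2)\geq m_*^2$. So $M=\pm m_*$ almost surely.

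Let $\mu^+$ be $\mu$ conditioned on the event $M=m_*$. By symmetry $\mu=\frac12(\mu^++\mu^-)$. On this event Lemma~\ref{lem:dom} shows that $\overline F=\lim_{h\downarrow0}\mu_h(F)$. The event is invariant under $\bZ^2$, so
\[
\mu^+(F)=\mu^+(\overline F)=\lim_{h\downarrow0}\mu_h(F),\qquad F\in\cF .
\]
Therefore $\mu$ depends neither on the subsequence nor on the geometry, and the sequence converges. In particular $\mu$ is admissible by~\cite{DDJ}.

The measure $\mu^+$ inherits Euclidean invariance, reflection positivity and the FKG inequality from the measures $\mu_h$. Since $\mu^+\leq2\mu$, it satisfies the regularity bound on a smaller ball, by Jensen's inequality. So it is a pure phase by Lemma~\ref{lem:mixing}. If $m_*=0$, then $\mu=\mu^+$. If $m_*>0$, then $M$ is not constant and $\mu$ is not mixing.
\end{proof}

\begin{lem}\label{lem:twopoint}
For every $L$ there is $C_L$ such that for $h\in(0,1]$ and all large $R$, in both geometries,
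\[
\av{S_L^2}_{R,h}-\av{S_L^2}_{R,0}\leq C_L\big(e_R(a,h)-e_R(a,0)\big).
\]
\end{lem}
\begin{proof}
In a quartic ferromagnet put $U_{xy}=\av{\phi_x^3\phi_y}-3G_{xx}G_{xy}$. Integration by parts gives
\[
(AG)_{xy}+3g_xG_{xx}G_{xy}+g_xU_{xy}=1_{x=y}+b_xm_y .
\]
Subtract the same equation at zero field, and set $D=G(b)-G(0)$, which has non-negative entries. Lemma~\ref{lem:ineq}~(D) says that $U(b)\leq U(0)$, so
\[
(AD)_{xy}+3g_xG_{xx}(b)D_{xy}\geq-3g_xD_{xx}G_{xy}(0).
\]
We apply this to the lattice model with $y=0$. By~\eqref{eq:param} the divergent terms $\cG^\epsilon_{xx}$ cancel on the left side.

Let $\delta=e_R(a,h)-e_R(a,0)$ and $D(x)=G_{R,h}(x,0)-G_{R,0}(x,0)$. By Lemma~\ref{lem:cont}~(B), $D$ is continuous and non-negative, $D(0)=\delta$, and in the sense of distributions
\[
\big(-\Delta+w_R(a+3\lambda e_R(a,h))\big)D\geq-3\lambda w_R\,\delta\,G_{R,0}(\cdot,0).
\]
Put $\xi(x)=1+\log_+|x|^{-1}$. By Lemma~\ref{lem:bounds} there are constants $s,C>0$ such that $(s^2-\Delta)D\geq-C\delta\xi$ on any fixed disc, once $R$ is large. The function $\tilde D=D+C\delta(s^2-\Delta)^{-1}\xi$ is continuous and satisfies $\tilde D\geq D$, $\tilde D(0)\leq C'\delta$ and $(s^2-\Delta)\tilde D\geq0$. By the mean value inequality for supersolutions, its average over the circle of radius $r$ is at most $\mathrm I_0(sr)\tilde D(0)$, where $\mathrm I_0$ is the modified Bessel function. Thus $\int_{|x|<r}D\leq C_r\delta$. By homogeneity of $\Sigma_R$ the same bound holds on geodesic discs around any point. Integrating over the center gives the claim.
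\end{proof}

\section{Sharpness}\label{sec:sharp}

\begin{prop}\label{prop:sharp}
In either geometry, $m_*(a)=0$ for $a>a_c$ and $m_*(a)^2\geq\frac2{9\lambda}(a_c-a)$ for $a<a_c$. In particular $a_c=\sup\{a\,|\,m_*(a)>0\}$ does not depend on the geometry.
\end{prop}

We use the differential inequality of~\cite{ABF}. For Ising spins it contains derivatives with respect to all couplings, and the nearest neighbor coupling of our lattice model diverges in the continuum scaling. The point of the next lemma is that only the couplings inside a site survive the limit of Remark~\ref{rem:GS}. The Ising step follows~\cite{DCT}.

\begin{lem}\label{lem:ABF}
In every quartic ferromagnet,
\[
m_x\leq\sum_yG^T_{xy}b_y+3\sum_yg_ym_y^2\av{\phi_x;\phi_y^2}.
\]
\end{lem}
\begin{proof}
Consider an Ising model on a finite set $W$ with couplings $J_{uv}\geq0$. Represent its non-negative field by couplings $J_{u\fg}$ to a spin $\sigma_\fg=1$, and put $\mathsf m_v=\av{\sigma_v}$. For $S\subset W$ let $\av\cdot_S$ be the model on $S$ without field. For $o\in S$ the Simon-Lieb inequality~\cite{Lieb}, in the form of~\cite[Lemma~2.7]{DCT}, reads
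\begin{equation}\label{eq:SL}
\mathsf m_o\leq\sum_{u\in S}\ \sum_{v\in(W\cup\{\fg\})\setminus S}J_{uv}\av{\sigma_o\sigma_u}_S\,\mathsf m_v .
\end{equation}

We use random currents on $W\cup\{\fg\}$ and the switching lemma~\cite{A82}. Let $[A;E]$ be the total weight of pairs of currents with sources $A$ and $\emptyset$ whose sum lies in the event $E$, divided by the total weight of sourceless pairs. We write $uv$ for $\{u\}\triangle\{v\}$. The switching lemma gives
\[
[\emptyset;o\leftrightarrow\fg]=\mathsf m_o^2,\qquad
[ou;o\not\leftrightarrow\fg]=\av{\sigma_o;\sigma_u},\qquad
[ou\,\triangle\,v\fg;o\not\leftrightarrow\fg]=\av{\sigma_o;\sigma_u\sigma_v}.
\]
Let $\cS$ be the set of vertices not connected to $\fg$. Apply~\eqref{eq:SL} with $S=\cS$ and average over sourceless pairs on the event $o\in\cS$. Given $\cS$, the currents vanish on its edge boundary and are otherwise unconstrained inside it. So the factor $\av{\sigma_o\sigma_u}_\cS$ inserts the sources $ou$, and
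\[
\mathsf m_o(1-\mathsf m_o^2)\leq\sum_{u\in W}\sum_{v\neq u}J_{uv}\,\mathsf m_v\,[ou;o\not\leftrightarrow\fg,\ v\leftrightarrow\fg].
\]
For $v=\fg$ the bracket equals $\av{\sigma_o;\sigma_u}$. For $v\in W$, condition on the cluster of $o$, which contains neither $v$ nor $\fg$. Let $\mathsf m_v'\leq\mathsf m_v$ be the mean of $\sigma_v$ in the model with this cluster removed. The event $v\leftrightarrow\fg$ has conditional probability $(\mathsf m_v')^2\leq\mathsf m_v\mathsf m_v'$, and the factor $\mathsf m_v'$ inserts the sources $v\fg$. So the bracket is at most $\mathsf m_v\av{\sigma_o;\sigma_u\sigma_v}$. We have shown that
\[
\mathsf m_o(1-\mathsf m_o^2)\leq\sum_{u\in W}J_{u\fg}\av{\sigma_o;\sigma_u}+\sum_{u,v\in W,\ u\neq v}J_{uv}\,\mathsf m_v^2\,\av{\sigma_o;\sigma_u\sigma_v}.
\]

Apply this to the model of Remark~\ref{rem:GS}, sum over the spins $o$ at the site $x$, and multiply by $c_xN^{-3/4}$. A spin at the site $y$ has mean $c_y^{-1}N^{-1/4}\av{\phi_y}$. The left side tends to $m_x$, and the first sum tends to $\sum_yG^T_{xy}b_y$. In the second sum the couplings $N^{-1}$ inside the site $y$ contribute $c_y^{-4}\av{\phi_y}^2\av{\phi_x;\phi_y^2}$, and all other couplings contribute $O(N^{-1/2})$. Since $c_y^{-4}=3g_y$, the lemma follows.
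\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
By Lemma~\ref{lem:ineq}, $\chi_R(a,0)$ is non-increasing in $a$ and $m_R(a,h)\leq h\chi_R(a,0)$. Hence $m_*(a)=0$ for $a>a_c$.

Multiply the inequalities of Lemmas~\ref{lem:ABF} and~\ref{lem:ineq}~(B) by $\epsilon^2w_R(x)$, sum over the sites, and pass to the continuum limit with Lemma~\ref{lem:cont}. For $h>0$ we obtain
\begin{equation}\label{eq:PDI}
m_R\leq h\,\partial_hm_R-6\lambda m_R^2\,\partial_am_R,\qquad-\partial_am_R\leq m_R\,\partial_hm_R .
\end{equation}
We integrate these inequalities as in~\cite{ABF}. Together they give $\partial_h(h/m_R)\leq3\lambda\,\partial_hm_R^2$, and so
\[
h\leq m_R(a,h)/\chi_R(a,0)+3\lambda m_R(a,h)^3 .
\]
Let $a<a'<a_c$, and write $m(\cdot,h)=\lim_Rm_R(\cdot,h)$ for $h>0$. Since $\sup_R\chi_R(a',0)=\infty$, we get $m(a',h)\geq(h/3\lambda)^{1/3}$.

The first inequality in~\eqref{eq:PDI} can be written as $h^{-1}\leq\partial_h\log m_R-3\lambda h^{-1}\partial_am_R^2$. Integrate it over $[a,a']\times[h_0,h_1]$, use the monotonicity of $m_R$, and let $R\to\infty$. This yields
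\[
(a'-a)\log\frac{h_1}{h_0}\leq(a'-a)\log\frac{m(a,h_1)}{m(a',h_0)}+3\lambda\,m(a,h_1)^2\log\frac{h_1}{h_0}.
\]
Dividing by $\log(1/h_0)$ and letting $h_0\to0$ gives $\frac23(a'-a)\leq3\lambda\,m(a,h_1)^2$. It remains to let $h_1\downarrow0$ and $a'\uparrow a_c$.
\end{proof}

\appendix

\section{Stochastic estimates}\label{sec:app}

Both lemmas are standard. We include proofs because we need uniformity in $R$.

\begin{lem}\label{lem:local}
The bounds~\eqref{eq:local} hold for every drift $u$. They also hold with the cell replaced by $\Sigma_R$, with constants depending on $R$.
\end{lem}
\begin{proof}
Let $I=I_u$ and $\mathcal N=\|I\|^n_{L_n(\square)}+\|I\|^2_{H^1(\square)}$, so that $\bE\mathcal N\leq\cE_\square(u)$. By the binomial formula for Wick powers, $Y_\square(X+I)$ is the sum of $\frac\lambda n\int_\square I^n\rd\rho_R$, a centered term, and multiples of $\int_\square\wick{X^j}I^k\,\rd\rho_R$ with $1\leq k\leq n-1$.

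Put $\theta=1/n$ and $1/q=\theta/2+(k-\theta)/n$, so that $k/n\leq1/q<1$. We have $|s^k-t^k|\leq C|s-t|^\theta(|s|+|t|)^{k-\theta}$. By H\"older's inequality, the increments of $I^k$ over a displacement $\xi$ are bounded in $L_q(\square)$ by $C|\xi|^\theta\mathcal N^{1/q}$. Since $\theta/2<1/q$, extension by zero is bounded on $W^{\theta/2,q}(\square)$. Hence
\[
\|1_\square w_RI^k\|_{W^{\theta/2,q}(\bR^2)}\leq C(1+\mathcal N)^{1/q}.
\]
By~\eqref{eq:green} and hypercontractivity, the Wick powers of $X$, localized near $\square$, have all moments in the dual space, uniformly in $R$. Young's inequality now gives
\[
\bE\Big|\int_\square\wick{X^j}I^k\,\rd\rho_R\Big|\leq\eta\,\cE_\square(u)+C_\eta
\]
for every $\eta>0$. Taking $\eta$ small proves~\eqref{eq:local}. On $\Sigma_R$ the same argument applies with a finite partition of unity.
\end{proof}

\begin{lem}\label{lem:flat}
Let $W=t(S_L+F_L)$ with $L$ fixed. Then $Z_{R,L}[W]\to Z_{\infty,L}[W]$ as $R\to\infty$.
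\end{lem}
\begin{proof}
Apply~\eqref{eq:BD} and~\eqref{eq:local} with $\lambda$ replaced by $q\lambda$. This shows that $e^{-Y_{\Lambda_L}(X)}$ is bounded in every $L_q$, uniformly in $R$. The same holds for $e^{W(X)}$. So it suffices to prove that $(Y_{\Lambda_L}(X),W(X))$ converges in law.

Replace $X$ by its mollification at scale $\delta$, Wick ordered with respect to its own covariance. For fixed $\delta$ this is a smooth Gaussian field whose covariance converges with all derivatives, so convergence in law holds. The mean square error of the replacement is a sum of integrals of powers of $\cG_R$ and of its mollifications. By~\eqref{eq:green} the kernels $\cG_R$ form a relatively compact family in $L_{n,\mathrm{loc}}$. Hence the error tends to zero as $\delta\to0$, uniformly in $R$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{A82} M. Aizenman, \emph{Geometric analysis of $\phi^4$ fields and Ising models}, Commun. Math. Phys. 86 (1982).
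\bibitem{ABF} M. Aizenman, D. Barsky, R. Fern\'andez, \emph{The phase transition in a general class of Ising-type models is sharp}, J. Stat. Phys. 47 (1987).
\bibitem{ADC} M. Aizenman, H. Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models}, Ann. Math. 194 (2021).
\bibitem{AF} M. Aizenman, R. Fern\'andez, \emph{On the critical behavior of the magnetization in high-dimensional Ising models}, J. Stat. Phys. 44 (1986).
\bibitem{AG} M. Aizenman, R. Graham, \emph{On the renormalized coupling constant and the susceptibility in $\phi^4_4$ field theory and the Ising model in four dimensions}, Nucl. Phys. B 225 (1983).
\bibitem{BG} N. Barashkov, M. Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. 169 (2020).
\bibitem{BDW} R. Bauerschmidt, B. Dagallier, H. Weber, \emph{Holley-Stroock uniqueness method for the $\varphi^4_2$ dynamics}, arXiv:2504.08606.
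\bibitem{Bod} T. Bodineau, \emph{Translation invariant Gibbs states for the Ising model}, Probab. Theory Relat. Fields 135 (2006).
\bibitem{BD} M. Bou\'e, P. Dupuis, \emph{A variational representation for certain functionals of Brownian motion}, Ann. Probab. 26 (1998).
\bibitem{BFS} D. Brydges, J. Fr\"ohlich, T. Spencer, \emph{The random walk representation of classical spin systems and correlation inequalities}, Commun. Math. Phys. 83 (1982).
\bibitem{CJN} F. Camia, J. Jiang, C. Newman, \emph{Monotonicity of Ursell functions in the Ising model}, Commun. Math. Phys. 401 (2023), arXiv:2207.12247.
\bibitem{DDJ} P. Duch, W. Dybalski, A. Jahandideh, \emph{Stochastic quantization of two-dimensional $P(\Phi)$ Quantum Field Theory}, arXiv:2311.04137.
\bibitem{DHYZ} P. Duch, M. Hairer, J. Yi, W. Zhao, \emph{Ergodicity of infinite volume $\Phi^4_3$ at high temperature}, arXiv:2508.07776.
\bibitem{DCT} H. Duminil-Copin, V. Tassion, \emph{A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model}, Commun. Math. Phys. 343 (2016).
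\bibitem{FS} J. Fr\"ohlich, B. Simon, \emph{Pure states for general $P(\phi)_2$ theories: construction, regularity and variational equality}, Ann. Math. 105 (1977).
\bibitem{GJ} J. Glimm, A. Jaffe, \emph{Quantum Physics: A Functional Integral Point of View}, 2nd ed., Springer, 1987.
\bibitem{GJS74} J. Glimm, A. Jaffe, T. Spencer, \emph{The Wightman axioms and particle structure in the $P(\phi)_2$ quantum field model}, Ann. Math. 100 (1974).
\bibitem{GJS75} J. Glimm, A. Jaffe, T. Spencer, \emph{Phase transitions for $\phi^4_2$ quantum fields}, Commun. Math. Phys. 45 (1975).
\bibitem{GJS76} J. Glimm, A. Jaffe, T. Spencer, \emph{A convergent expansion about mean field theory I, II}, Ann. Phys. 101 (1976).
\bibitem{GRS75} F. Guerra, L. Rosen, B. Simon, \emph{The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics}, Ann. Math. 101 (1975).
\bibitem{GRS76} F. Guerra, L. Rosen, B. Simon, \emph{Boundary conditions for the $P(\phi)_2$ Euclidean field theory}, Ann. Inst. H. Poincar\'e A 25 (1976).
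\bibitem{GPPS} T. Gunaratnam, C. Panagiotis, R. Panis, F. Severo, \emph{Random tangled currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition}, arXiv:2211.00319.
\bibitem{J26} A. Jahandideh, \emph{Stochastic quantization and Osterwalder-Schrader axioms for quantum field theory models}, arXiv:2610.34063.
\bibitem{LML} J. Lebowitz, A. Martin-L\"of, \emph{On the uniqueness of the equilibrium state for Ising spin systems}, Commun. Math. Phys. 25 (1972).
\bibitem{Lieb} E. Lieb, \emph{A refinement of Simon's correlation inequality}, Commun. Math. Phys. 77 (1980).
\bibitem{OS} K. Osterwalder, R. Schrader, \emph{Axioms for Euclidean Green's functions II}, Commun. Math. Phys. 42 (1975).
\bibitem{Rao} A. Raoufi, \emph{Translation-invariant Gibbs states of the Ising model: general setting}, Ann. Probab. 48 (2020).
\bibitem{Si73} B. Simon, \emph{Correlation inequalities and the mass gap in $P(\phi)_2$. I}, Commun. Math. Phys. 31 (1973).
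\bibitem{Si75} B. Simon, \emph{Correlation inequalities and the mass gap in $P(\phi)_2$. II}, Ann. Math. 101 (1975).
\bibitem{Simon} B. Simon, \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}, Princeton University Press, 1974.
\bibitem{SG} B. Simon, R. Griffiths, \emph{The $(\phi^4)_2$ field theory as a classical Ising model}, Commun. Math. Phys. 33 (1973).
\bibitem{Ust} A. S. \"Ust\"unel, \emph{Variational calculation of Laplace transforms via entropy on Wiener space and applications}, J. Funct. Anal. 267 (2014).
\end{thebibliography}

\end{document}
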